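\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\p}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{Thm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp regularity on worm domains]{The exact range of regularity of the Bergman projection on the Diederich--Forn\ae ss worm domains}
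\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all the Sobolev spaces $W^{s,p}$, $s\ge0$, $1<p<\infty$, that are preserved by the Bergman projection of the smoothly bounded worm domain $\cW_\mu$, whose total winding is $2\mu$. The projection is bounded on $W^{s,p}$ if and only if
$$|s+1-2/p|<\pi/(2\mu).$$
In particular, the known obstructions to regularity in $W^{s,2}$ and in $L^p$ are the only ones. For the unbounded worm $\cW_\infty$ we strengthen the irregularity theorem of Krantz, Peloso and Stoppato: no nonzero element of the Bergman space lies in $L^p$ for any $p\ne2$.
\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the Bergman projection on the worm domains
$$
\cW_\mu=\big\{(z_1,z_2)\in\C\times\C^*:\ \big|z_1-e^{i\log|z_2|^2}\big|^2<1-\eta(\log|z_2|^2)\big\}
$$
of Diederich and Forn\ae ss \cite{DF}. Here $0<\mu<\infty$, and $\eta\ge0$ is any smooth, even, convex function with $\eta^{-1}(0)=[-\mu,\mu]$. The domain $\cW_\mu$ is smooth, bounded and pseudoconvex, and its boundary contains the annulus $\{z_1=0,\ |\log|z_2|^2|\le\mu\}$. The choice $\eta\equiv0$ gives the unbounded worm $\cW_\infty$. We write $P_\mu$ for the orthogonal projection of $L^2(\cW_\mu)$ onto the subspace $A^2(\cW_\mu)$ of holomorphic functions, and we set
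$$\nu=\pi/(2\mu).$$
The Sobolev spaces $W^{s,p}$ of fractional order are defined by complex interpolation between those of integer order. The real method with second index $p$ may be used instead, with no change in the statements or the proofs.

Let us recall what is known about irregularity. Building on work of Kiselman \cite{Ki}, Barrett \cite{Ba} proved that $P_\mu$ is unbounded on $W^{s,2}$ for $s\ge\nu$. Christ \cite{Ch96} went on to show that it does not preserve $C^\infty(\overline{\cW}_\mu)$. Barrett's method also gives unboundedness on $L^p$ for $|\frac1p-\frac12|\ge\frac\nu2$; see Krantz and Peloso \cite{KP}, who studied $L^p$ estimates on non-smooth model domains. Barrett and \c Sahuto\u glu \cite{BS} extended the method to $W^{s,p}$ and to higher dimensions. For $\mu=\infty$, Krantz, Peloso and Stoppato \cite{KPS} proved that $P_\infty$ preserves neither $W^{s,2}$ for $s>0$ nor $L^p$ for $p\neq2$. With Monguzzi \cite{KMPS}, they later treated all the spaces $W^{s,p}$, as well as smooth unbounded worms. The analysis of $\cW_\mu$ for finite $\mu$ is named in \cite{KPS} as the eventual aim of this work.

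Less is known about regularity. Boas and Straube \cite{BoS} obtained boundedness on $W^{s,2}$ for $s\le\nu/2$, when $s$ is an integer or $s=\frac12$. The theorem of Berndtsson and Charpentier \cite{BC}, combined with Liu's computation \cite{Liu} of the Diederich--Forn\ae ss index of $\cW_\mu$, gives boundedness for $s<\pi/(4\mu+2\pi)$. Neither result goes beyond half of Barrett's threshold. We know of no earlier proof that $P_\mu$ is bounded on $L^p(\cW_\mu)$ for any $p\ne2$.

Our main result closes these gaps. Boundedness means the norm inequality on the dense subspace $C^\infty(\overline{\cW}_\mu)$.

\begin{Thm}\label{main}
Let $0<\mu<\infty$, $s\ge0$ and $1<p<\infty$. Then $P_\mu$ is bounded on $W^{s,p}(\cW_\mu)$ if and only if
$$\Big|s+1-\frac2p\Big|<\nu .$$
In particular, $P_\mu$ is bounded on $W^{s,2}$ exactly when $s<\nu$, and on $L^p$ exactly when $|\frac1p-\frac12|<\frac\nu2$.
\end{Thm}

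As $\mu\to\infty$, the last two ranges shrink to $s=0$ and $p=2$, in agreement with \cite{KPS}. In the limit case we prove a stronger statement than unboundedness.

\begin{Thm}\label{infinite}
Let $h\in A^2(\cW_\infty)$. If $h\in L^p(\cW_\infty)$ for some $p\in[1,\infty]$, $p\neq2$, then $h=0$. If $h\in W^{s,2}(\cW_\infty)$ for some $s>0$, then $h$ is invariant under rotations of $z_2$. Consequently, there is $f\in C_c^\infty(\cW_\infty)$ such that $P_\infty f\notin W^{s,p}(\cW_\infty)$ for every $(s,p)\ne(0,2)$.
\end{Thm}

Most of the paper is devoted to the positive half of Theorem \ref{main}. We regard the worm as a family of discs. On functions holomorphic in each disc, $\dbar$ becomes a connection acting by M\"obius vector fields. Differentiating $m$ times along the discs produces a scalar potential equal to $m+1$ times the curvature. For large $m$ this potential controls every error away from the annulus. On the annulus, what remains is the first Dirichlet eigenvalue $\nu^2$ of $[-\mu,\mu]$.

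Several of the ideas have earlier sources. Bundles of Bergman spaces and their curvature were studied by Berndtsson \cite{Be09}, who also applied differential inequalities for the modulus to the $\dbar$-equation in one variable \cite{Be92}. A Dirichlet problem on the annulus appears in \cite{Ch96}, and a radius adapted to a curvature in \cite{Ch91}. Our radius is the diagonal of a one-dimensional Green function, for which see \cite{DH,CS}. The localization in Section \ref{back} is modelled on Fefferman's \cite{Fe}. The proof of necessity follows the scaling method of \cite{Ba,BS}.

\section{Basic facts about $\cW_\mu$}\label{basic}

Until Section \ref{irr}, $\mu$ is finite. Let $a>\mu$ be defined by $\eta(a)=1$. Put $z=z_1$ and $z_2=e^{\zeta/2}$, with $\zeta=x+iy\in\C/4\pi i\mathbb Z$. The worm becomes $\Omega=\Omega_0$, where
$$\Omega_\eps=\{(z,\zeta):\ |z-e^{ix}|^2<1-\eta(x)-\eps\}.$$
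Multiplication by $z_2/2$ preserves the Sobolev spaces and carries $P_\mu$ to the Bergman projection $P$ of $\Omega$. For any function $\tilde\eta(x)$ we have
$$
e^y\big(|z-e^{ix}|^2-1+\tilde\eta\big)=|ze^{-i\zeta/2}|^2-2\Re(ze^{-i\zeta})+e^y\tilde\eta .
$$
This is strictly plurisubharmonic where $\tilde\eta''+\tilde\eta>0$. Hence $\Omega_\eps$ is strongly pseudoconvex for small $\eps>0$.

We shall use the following known results. In (F1)--(F4), $G$ is a smoothly bounded pseudoconvex domain in $\C^2$ and $d$ is the distance to its boundary. Throughout, $1<p<\infty$ and $p'=p/(p-1)$.

\begin{itemize}
\item[(F1)] If $s\ge0$, $m=\lfloor s\rfloor+1$ and $h$ is holomorphic, then $\|h\|_{W^{s,p}}\approx\sum_{|\alpha|\le m}\|d^{m-s}\p^\alpha h\|_{L^p}$ \cite[Theorems 4.1 and 4.2]{JK}.
\item[(F2)] If $G$ is strongly pseudoconvex, its $\dbar$-Neumann operator preserves $C^\infty(\overline G)$ \cite{ChSh}. Its Bergman projection is bounded on $W^{s,p}$ for all $s\geq0$ \cite{PS}, and its Bergman kernel is smooth on $\overline G\times\overline G$ off the boundary diagonal \cite{Ke}.
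\item[(F3)] Closed $(0,1)$-forms $v$ in the domain of $\dbar^*$ satisfy $\|v\|_{L^2}\le C\|\dbar^*v\|_{L^2}$, with $C$ depending only on the diameter of $G$ \cite{ChSh}. For each $j\ge0$, there is a linear solution operator for $\dbar$ on closed $(0,1)$-forms that is bounded on $W^{j,2}$ \cite{Ko}. Hence, for each $j$, there is one that is bounded from $C^{j+3}(\overline G)$ to $C^j(\overline G)$.
\item[(F4)] For each $j$ there is a linear differential operator $\Phi$ with coefficients in $C^\infty(\overline G)$ such that, for $g\in C^\infty(\overline G)$, the function $\Phi g$ vanishes to order $j$ on $\p G$ and $g-\Phi g\perp A^2(G)$ \cite{Bell}.
\item[(F5)] On the unit disc $\D$ let $\delta=1-|\omega|^2$. For $s\in\R$, let $\cB^s_p$ be the space of holomorphic functions with finite norm
$$\sum_{j<m}|F^{(j)}(0)|+\|\delta^{m-s}F^{(m)}\|_{L^p(\D)},$$
where $m\geq0$ is an integer and $m>s$. Different choices of $m$ give equivalent norms, locally uniformly in $s$. Polynomials are dense in $\cB^s_p$, and its dual under the $L^2(\D)$ pairing is $\cB^{-s}_{p'}$ \cite{ZZ}.
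\end{itemize}
For $F=\sum F_n\omega^n$ and $N\geq0$ we also have the elementary bounds
\begin{equation}\label{taylor}
|F_n|\lesssim(n+1)^{N+1}\|F\|_{\cB_p^{-N}},\qquad \|F\|_{\cB_p^{-N}}\lesssim\sum_n(n+1)^{-N}|F_n| .
\end{equation}

\section{Reduction to a bundle of discs}\label{bundle}

Fix $b\in(\mu,a)$. We work over $|x|\le b$, with $\eps\ge0$ small. \emph{All constants are independent of $\eps$.} Set
$$R=\sqrt{1-\eta-\eps},\qquad r=R'/R,\qquad q=\eta''+\eta+\eps .$$
We introduce the coordinate $\omega\in\D$ by $z=e^{ix}(1-R\omega)$, and identify a function $f$ on $\Omega_\eps$ with $f\,\p z/\p\omega$. This identification is unitary on $L^2$. We call a function \emph{fiberwise holomorphic} if it is holomorphic in $\omega$. We let $\cO_b$ be the space of those that are smooth up to $|\omega|=1$ and have compact support in $|x|<b$. We write $\p=\p/\p\omega$, and $\Pi$ for the Bergman projection in the variable $\omega$.

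For $s\in\R$ put
$$\|F\|_{s,p,b}^p=\int_{|x|<b}\|F(\cdot,\zeta)\|^p_{\cB^s_p}\,dV(\zeta).$$
The operator $\Pi$ commutes with $\p_x$ and $\p_y$, and is bounded on $W^{j,p}(\D)$. In particular it preserves smoothness, and
\begin{equation}\label{Pi}
\|\Pi f\|_{s,p,b}\lesssim\|f\|_{W^{s,p}(\Omega_\eps)},\qquad s\ge0 .
\end{equation}
For integer $s$ this follows from Fubini's theorem. For other $s$ it follows by interpolation of weighted $L^p$ spaces, applied to $f\mapsto\p^m\Pi f$.

For a polynomial $V(\omega)$ and an integer $k\geq1$, let $\cL^k_VF=V\p F+kV'F$. Then $[\cL^k_V,\cL^k_W]=\cL^k_{VW'-WV'}$. We define
\begin{align*}
D_k&=\p_x+i\p_y+\cL^k_V, & V&=\frac iR-(i+r)\omega,\\
D_k^*&=-\p_x+i\p_y+\cL^k_{V^*}, & V^*&=(i-r)\omega-\frac iR\omega^2,
\end{align*}
and we write $D=D_1$, $D^*=D_1^*$.

The polynomial $V$ is $\p\omega/\p x$ at fixed $z$. So, on fiberwise holomorphic functions, $D$ represents the operator $2\p/\p\bar\zeta$ of $\Omega_\eps$. On polynomials in $A^2(\D)$, the operator $\cL^1_\omega$ is symmetric and $\cL^1_1$ is adjoint to $\cL^1_{\omega^2}$. So $D^*$ is the formal adjoint of $D$. Since $\cL^1_VF=\p(VF)$, Leibniz's rule gives
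\begin{equation}\label{comm}
\p^mD=D_k\p^m,\qquad \p^mD^*=D_k^*\p^m-\frac{ikm}{R}\,\p^{m-1}\qquad(k=m+1).
\end{equation}

Write $V=V_1+iV_2$ and $V^*=-V_1+iV_2$, where
$$V_1=\frac{i}{2R}(1-\omega)^2+i\Big(\frac1R-1\Big)\omega,\qquad V_2=\frac{1-\omega^2}{2R}+ir\omega .$$
Moreover $[D_k,D_k^*]=2\cL^k_\Theta$, where $2\Theta=\p_x(V+V^*)+V(V^*)'-V^*V'$. Explicitly,
$$\Theta=\beta_0\omega-\tfrac12(\gamma+\bar\gamma\omega^2),\qquad \beta_0=R^{-2}-r',\qquad \gamma=(1+2ir)/R .$$
We introduce the real vector fields
$$X_1=\p_x+V_1\p+\overline{V_1}\,\dbar,\qquad X_2=\p_y+V_2\p+\overline{V_2}\,\dbar,\qquad Z=\Theta\p+\overline\Theta\,\dbar,$$
in which $\dbar=\p/\p\bar\omega$. We also introduce the measure $d\tau=\delta^{-2}dV(\omega)\,dx\,dy$ and the functions
$$\ell=\beta_0(1+|\omega|^2)-2\Re(\bar\gamma\omega),\qquad \beta=\ell/\delta .$$
A direct computation gives
\begin{equation}\label{logdelta}
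X_1\log\delta=\Re V_1'=-\frac{\Im\omega}R,\qquad X_2\log\delta=\Re V_2'=-\frac{\Re\omega}R,\qquad Z\log\delta=\Re\Theta'-\beta .
\end{equation}
Thus $X_1$ and $X_2$ have divergence zero with respect to $d\tau$, while $Z$ has divergence $2\beta$.

Let $\nabla_j=X_j+ik\Im V_j'$ and $T=Z+k\beta+ik\Im\Theta'$. If $u$ is fiberwise holomorphic and $U=\delta^ku$, then \eqref{logdelta} yields
\begin{equation}\label{weitz}
\begin{aligned}
\delta^kD_ku&=(\nabla_1+i\nabla_2)U, & \delta^kD_kD_k^*u&=(-\nabla_1^2-\nabla_2^2+T)U,\\
\delta^kD_k^*u&=(-\nabla_1+i\nabla_2)U,\qquad & \delta^kD_k^*D_ku&=(-\nabla_1^2-\nabla_2^2-T)U .
\end{aligned}
\end{equation}
We write $X=(X_1,X_2)$, $\nabla=(\nabla_1,\nabla_2)$ and $\Delta_X=X_1^2+X_2^2$.

\begin{lem}\label{size}
We have $\ell\approx q+|1-\omega|^2$ and $|\Theta|\le\ell/2$. Moreover, for $j=1,2$, the quantities
$$X_j\omega,\quad X_j^2\omega,\quad X_1\log\delta,\quad 1+X_2\log\delta,\quad X_j^2\log\delta$$
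are all $O(\sqrt\ell)$.
\end{lem}

\begin{proof}
For $x\geq\mu$ we have $\eta'(x)^2=2\int_\mu^x\eta'\eta''\lesssim\eta(x)$. Since $r=-\eta'/(2R^2)$, it follows that $r^2\lesssim q$. Next, $R^2\beta_0=1+\eta''/2+2R^2r^2$, and therefore
$$R^4(\beta_0^2-|\gamma|^2)=q+(\eta''/2+2R^2r^2)^2\approx q .$$
Hence $\beta_0-|\gamma|\approx q$. With $\omega_0=\gamma/|\gamma|$ we have $|\omega_0-1|^2\lesssim q$ and
$$\ell=(\beta_0-|\gamma|)(1+|\omega|^2)+|\gamma||\omega-\omega_0|^2,\qquad
\Theta=(\beta_0-|\gamma|)\omega-\tfrac12\bar\gamma(\omega-\omega_0)^2 .$$
This proves the first two claims. In particular $1-\omega$, $r$ and $1/R-1$ are $O(\sqrt\ell)$, and hence so are $V_1$, $V_2$ and $\p_xV_1$. The remaining claims follow from this and \eqref{logdelta}.
\end{proof}

\section{Weighted estimates on the bundle}\label{weighted}

We first construct a length scale in the variable $\zeta$. Some care is needed because $\eta''$ may oscillate arbitrarily near $\pm\mu$.

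Cut off $q$ outside $[-a,a]$, so that it is smooth, nonnegative and compactly supported. For $\lambda,\kappa\ge1$ let $Q=\lambda q+\kappa$, and let $G(x,t)$ be the Green function of $-d^2/dx^2+Q$ on $\R$. Then $G(x,t)=\phi_-(\min(x,t))\,\phi_+(\max(x,t))$. Here $\phi_\pm$ are positive solutions, $\phi_-$ is increasing, $\phi_+$ is decreasing, and $\phi_-'\phi_+-\phi_-\phi_+'=1$. The function $g(x;\lambda,\kappa)=G(x,x)=\phi_-\phi_+$ is smooth in all its variables, and
\begin{equation}\label{g}
|g'|<1,\qquad g''=2Qg-\frac{1-g'^2}{2g},\qquad \frac1{2\sqrt{\sup Q}}\le g\le\frac12 .
\end{equation}
The last bounds come from comparison with constant potentials. We also have $G(x,t)\le g(x)$, $|\p_xG(x,t)|\le G(x,t)/g(x)$ and $\int G(x,t)Q(t)\,dt=1$.

Let $E_1=\lambda\p_\lambda$, $E_2=\kappa\p_\kappa$ and $Q_i=E_iQ$, so that $0\le Q_i\le Q$. The resolvent identity gives
$$E_iG(x,t')=-\int G(x,t)Q_i(t)G(t,t')\,dt .$$
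Applying this once and twice, and using the three facts just listed, we get
\begin{equation}\label{Eg}
|E_ig|\le g,\qquad |E_iE_jg|\le3g,\qquad |\p_xE_ig|\le2 .
\end{equation}

From now on we substitute
$$\lambda=1/\delta,\qquad\kappa=1+|1-\omega|^2/\delta .$$
We denote by $\rho$ and $\dot\rho$ the resulting values of $g$ and $g'$. By Lemma \ref{size} and \eqref{g}, we have $Q\approx1+\beta$ and $\delta^{1/2}\lesssim\rho\le\frac12$. We set $\Lambda=\rho^{-1}+\sqrt Q$, so that $\Lambda^2\approx\rho^{-2}+\beta$.

\begin{lem}\label{radius}
We have $X_1\rho=\dot\rho+O(\rho\sqrt Q)$, $X_2\rho=O(\rho\sqrt Q)$, $Z\rho=O(\rho\beta)$, and
$$X_1\dot\rho=2Q\rho-\frac{1-\dot\rho^2}{2\rho}+O(\sqrt Q),\qquad
\Delta_X\rho=-\frac{1-\dot\rho^2}{2\rho}+O(\sqrt Q+\rho Q).$$
\end{lem}

\begin{proof}
Let $n=|1-\omega|^2$. By Lemma \ref{size}, $|X_jn|\lesssim\sqrt{n\ell}$ and $|X_j^2n|\lesssim\ell$. Hence $|X_j\kappa|\lesssim\sqrt{\kappa\beta}+\kappa$ and $|X_j^2\kappa|\lesssim\beta$. It follows that, for $L=\log\kappa$ as well as for $L=\log\lambda$,
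$$|X_jL|\lesssim\sqrt Q,\qquad |X_j^2L|\lesssim Q,\qquad |ZL|\lesssim|\Theta|/\delta\lesssim\beta .$$
Now apply the chain rule together with \eqref{g} and \eqref{Eg}.
\end{proof}

We call a smooth positive function $W$ \emph{tame} if $\delta^C\lesssim W\lesssim\delta^{-C}$ for some $C$, and
$$|X\log W|\lesssim\Lambda,\qquad |Z\log W|\lesssim\beta .$$
Products and powers of tame functions are tame, and $\rho$ is tame.

For the rest of this section, $\sigma(x)$ is a smooth real function which, near $[-\mu,\mu]$, equals a constant $\sigma_0$ with $|\sigma_0|<\nu$. The next lemma is the only step of the regularity proof where the value of $\nu$ matters.

\begin{lem}\label{barrier}
For $0<\theta<1$ there are a tame function $\psi\approx\delta^{\sigma(x)}\rho^\theta$ and constants $c,C>0$ such that
$$\Delta_X\psi\le(-c\rho^{-2}+C\beta)\psi .$$
\end{lem}

\begin{proof}
Choose $\nu'$ with $|\sigma_0|<\nu'<\nu$. Since $\nu'\mu<\pi/2$, there is a smooth positive function $\varphi(x)$ equal to $\cos\nu'x$ near $[-\mu,\mu]$. Let $\psi_0=\delta^{\sigma(x)}\varphi(x)$.

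For $x$ near $[-\mu,\mu]$, Lemma \ref{size} gives
$$\Delta_X\psi_0/\psi_0=\sigma_0^2-\nu'^2+O(\sqrt\ell),$$
and $\ell\le\beta$. For the other $x$ we have $\beta\approx1/\delta$, whereas $|X\log\psi_0|^2$ and $\Delta_X\psi_0/\psi_0$ are $O(1+\log^2\delta)$. So, for some $c_0>0$, we have everywhere
$$\Delta_X\psi_0/\psi_0\le-c_0+C\beta,\qquad |X\log\psi_0|\lesssim\sqrt Q,\qquad|Z\log\psi_0|\lesssim\beta .$$

For $0<t<1$ let $\Gamma(\rho)=(\rho/(\rho+t))^\theta$ and $\vartheta=\rho\Gamma'/\Gamma=\theta t/(\rho+t)$. Then $\rho^2\Gamma''/\Gamma\le-(1-\theta)\vartheta$. By Lemma \ref{radius},
\begin{align*}
\frac{\Delta_X\Gamma(\rho)}{\Gamma(\rho)}&\le\frac{\vartheta}{\rho^2}\Big(\rho\Delta_X\rho-(1-\theta)(X_1\rho)^2\Big)\\
&\le\frac{\vartheta}{\rho^2}\Big(-\frac{1-\dot\rho^2}2-(1-\theta)\dot\rho^2+C\rho\sqrt Q+C\rho^2Q\Big).
\end{align*}
The first two terms in the last bracket add up to at most $-\min(\frac12,1-\theta)$.

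Put $\psi=\psi_0\Gamma(\rho)$. The cross term $2X\log\psi_0\cdot X\log\Gamma(\rho)$ is $O(\vartheta\Lambda\sqrt Q)$. By Young's inequality and $Q\lesssim1+\beta$,
$$\Delta_X\psi/\psi\le-c_0+C\beta+\vartheta\,(C_1-2c_1\rho^{-2}),$$
with positive constants independent of $t$. The quantity $\vartheta(C_1-c_1\rho^{-2})$ is nonpositive if $\rho^2\le c_1/C_1$. Otherwise it is at most $tC_1(C_1/c_1)^{1/2}$. We fix $t$ so small that this is at most $c_0$. Since $\vartheta\ge\theta t/(1+t)$, the lemma follows.
\end{proof}

Let $w=\delta^{-p\sigma(x)}$, which is tame, and define
$$\|u\|_*=\Big(\int|\delta^ku|^p\,w\,d\tau\Big)^{1/p}.$$

\begin{prop}\label{core}
If $k$ is large enough, depending on $p$, $b$ and $\sigma(\cdot)$, the following hold for all $u,h\in\cO_b$.
\begin{itemize}
\item[(a)] If $p\le2$, then $\|u\|_*+\|D_ku\|_*+\|D_k^*u\|_*\lesssim\|D_kD_k^*u\|_*$.
\item[(b)] If $p\ge2$, then $\|u\|_*+\|h\|_*\lesssim\|h+D_k^*u\|_*+\|D_kh\|_*$.
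\end{itemize}
\end{prop}

\begin{proof}
All integrals are taken with respect to $d\tau$. Let $U=\delta^ku$, and for tame $W$ put
$$\cE(U,W)=\int\big(|U|^{p-2}|\nabla U|^2+\Lambda^2|U|^p\big)W .$$
The first term is integrated over $\{U\ne0\}$; note that $\nabla U=0$ almost everywhere on $\{U=0\}$.

\emph{Step 1: integration by parts.} The functions $U$, $\nabla U$, $\nabla^2U$ are $O(\delta^k)$, and our weights do not depend on $k$. So for large $k$ there are no boundary terms, and
\begin{multline}\label{energy}
\Re\int(-\nabla_1^2-\nabla_2^2\pm T)U\cdot|U|^{p-2}\overline U\,W\\
=\int|U|^{p-2}\Big(|\nabla U|^2+(p-2)\big|X|U|\big|^2\Big)W+\int|U|^{p-1}X|U|\cdot XW\pm\int\beta_W|U|^pW .
\end{multline}
Here $\beta_W=k\beta-(2\beta+Z\log W)/p$, which lies between $k\beta/2$ and $2k\beta$ for large $k$. Also $|X|U||\le|\nabla U|$.

For $p<2$, one obtains \eqref{energy} by first using $(|U|^2+t)^{p/2-1}$ in place of $|U|^{p-2}$. The first integrand on the right is then at least $(p-1)(|U|^2+t)^{p/2-1}|\nabla U|^2W$, and all other terms converge as $t\to0$. Thus $\cE(U,W)<\infty$, and dominated convergence applies.

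For $p\ge2$ and $\Phi\in\delta^k\cO_b$, another integration by parts gives
\begin{equation}\label{first}
\Big|\int\nabla_j\Phi\cdot|U|^{p-2}\overline U\,W\Big|\lesssim\int|\Phi|\,|U|^{p-2}\big(|\nabla U|+\Lambda|U|\big)W .
\end{equation}

\emph{Step 2: coercivity.} Apply Lemma \ref{barrier} to $(\sigma,1/p')$ and to $(-\sigma,1/p)$, and call the resulting functions $\psi$ and $\psi_*$. Let
$$W=\psi^{1-p}\psi_*\approx\rho^{2-p}w,$$
and let $J$ be the left side of \eqref{energy} with the plus sign. We claim that
\begin{equation}\label{coercive}
\|u/\rho\|_*^p\lesssim\cE(U,W)\lesssim J .
\end{equation}
The first inequality is clear. For the second, write $|U|=v\psi$. The sum of the first two integrands on the right of \eqref{energy} is at least
$$X(v\psi)\cdot X(v^{p-1}\psi_*)=(p-1)v^{p-2}|Xv|^2\psi\psi_*+\frac1pX(v^p\psi)\cdot X\psi_*+\frac1{p'}X(v^p\psi_*)\cdot X\psi .$$
We drop the first term and integrate the others by parts. For large $k$, Lemma \ref{barrier} gives
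$$J\ge\int\Big(\frac{k\beta}2-\frac{\Delta_X\psi_*}{p\,\psi_*}-\frac{\Delta_X\psi}{p'\psi}\Big)|U|^pW\gtrsim\int\Lambda^2|U|^pW .$$
On the other hand, \eqref{energy} and Young's inequality give
$$\int|U|^{p-2}|\nabla U|^2W\lesssim J+\int\Lambda^2|U|^pW .$$
This proves \eqref{coercive}. We now fix $k$.

\emph{Step 3: proof of} (a). By \eqref{weitz} and H\"older's inequality, $J\lesssim\|\rho D_kD_k^*u\|_*\|u/\rho\|_*^{p-1}$. Hence $\cE(U,W)\lesssim\|D_kD_k^*u\|_*^p$. Since $p\le2$, H\"older's inequality also gives
$$\int|\nabla U|^pw\le\Big(\int|U|^{p-2}|\nabla U|^2\rho^{2-p}w\Big)^{p/2}\|u/\rho\|_*^{p(1-p/2)}\lesssim\cE(U,W).$$
This proves (a).

\emph{Step 4: proof of} (b). Let $F=h+D_k^*u$ and $F_1=D_kh$, so that $D_kD_k^*u=D_kF-F_1$. By \eqref{first} and the Cauchy--Schwarz and H\"older inequalities,
$$J\lesssim\cE(U,W)^{1/2}\big(\|F\|_*+\|\rho F_1\|_*\big)\|u/\rho\|_*^{p/2-1}.$$
Together with \eqref{coercive}, this gives
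\begin{equation}\label{ubound}
\|u/\rho\|_*\lesssim\|F\|_*+\|F_1\|_* .
\end{equation}

To estimate $h$, let $H=\delta^kh$ and
$$I=\|h\|_*^p,\qquad I_1=\int\rho^2\Lambda^2|H|^pw,\qquad \cF=\cE(H,\rho^2w),$$
so that $I\le I_1\le\cF$. We use \eqref{energy} for $H$, with the minus sign and the weight $\rho^2w$. Since $D_k^*D_kh=D_k^*F_1$, the left side can be estimated by \eqref{first}. We obtain
$$\cF\lesssim I_1+(I_1\cF)^{1/2}+\cF^{1/2}\|F_1\|_*\,I^{1/2-1/p}.$$
By Lemma \ref{radius}, $2\rho^2Q\le\rho X_1\dot\rho+\frac12+C\rho\sqrt Q$. We multiply by $|H|^pw$, integrate, and move $X_1$ off $\dot\rho$. Since $|\dot\rho|\le1$, we get
$$I_1\lesssim\int\rho\big(\Lambda|H|^p+|H|^{p-1}|\nabla H|\big)w\lesssim(I\cF)^{1/2}.$$
The last two displays imply that $\cF\lesssim I+\|F_1\|_*^p$.

Finally, we pair the equation $h=F-D_k^*u$ with $\delta^k|H|^{p-2}\overline Hw$. Using \eqref{first} once more,
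$$I\lesssim\|F\|_*I^{1-1/p}+\|u/\rho\|_*\,\cF^{1/2}I^{1/2-1/p}.$$
Either $\|h\|_*\le\|F_1\|_*$, or $\cF\lesssim I$ and then $\|h\|_*\lesssim\|F\|_*+\|u/\rho\|_*$. In both cases (b) follows from \eqref{ubound}.
\end{proof}

\section{The projection near the annulus}\label{middle}

Let $f\in C^\infty(\overline\Omega)$, and let $h_\eps$ be the Bergman projection of $f$ on $\Omega_\eps$. There is a fiberwise holomorphic $u_\eps$, with $\|u_\eps\|_{L^2}\lesssim\|f\|_{L^2}$, such that on $\Omega_\eps$
\begin{equation}\label{udef}
\la u_\eps,D\phi\ra=\la f-h_\eps,\phi\ra\quad\text{for all fiberwise holomorphic $\phi\in L^2$ with $D\phi\in L^2$.}
\end{equation}
Indeed, in the coordinates $(z_1,z_2)$ the function corresponding to $f-h_\eps$ is $\dbar^*v$. Here $v=v_1d\bar z_1+v_2d\bar z_2$ is the closed form given by the $\dbar$-Neumann operator, and we take $u_\eps=\frac12\Pi v_2$. The $L^2$ bound comes from (F3).

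Property \eqref{udef} determines $u_\eps$. In fact, for fiberwise holomorphic $g\in L^2$ the form $g\,d\bar\zeta$ is closed, so that $g=D\phi$ for some $\phi$ as above. We have
\begin{equation}\label{system}
Dh_\eps=0,\qquad h_\eps+D^*u_\eps=\Pi f .
\end{equation}
For $\eps>0$, (F2) shows that $h_\eps$ and $u_\eps$ are smooth up to $|\omega|=1$ over $|x|\le b$. We write $h=h_0=Pf$ and $u=u_0$.

In terms of Taylor coefficients in $\omega$, and omitting $\eps$, the system \eqref{system} reads
\begin{equation}\label{coeff}
\begin{aligned}
2\p_{\bar\zeta}h_n&=(n+1)\big[(i+r)h_n-iR^{-1}h_{n+1}\big],\\
2\p_\zeta u_n&=(n+1)\big[(i-r)u_n-iR^{-1}u_{n-1}\big]-(\Pi f-h)_n ,
\end{aligned}
\end{equation}
with $u_{-1}=0$.

\begin{lem}\label{limit}
Let $N\ge4$. Then
$$\|h_\eps\|_{-N,p,b}+\|u_\eps\|_{-N,p,b}+\|Du_\eps\|_{-N,2,b}\lesssim\|f\|_{L^2}.$$
As $\eps\to0$, we have $h_\eps\to h$ and $u_\eps\to u$ in the norm $\|\cdot\|_{-N,p,b}$, and $h_\eps\to h$ locally uniformly.
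\end{lem}

\begin{proof}
Extend $h_\eps$ and $u_\eps$ by zero to $\Omega$. A weak limit point of $h_\eps$ is holomorphic, and differs from $f$ by a function orthogonal to $A^2(\Omega)$. So it is $h$. A weak limit point of $u_\eps$ then satisfies \eqref{udef} on $\Omega$, so it is $u$.

Over a slightly larger interval than $|x|\le b$, the $n$-th Taylor coefficients of $h_\eps$ and $u_\eps$ have $L^2$ norm $O((n+1)^{1/2}\|f\|_{L^2})$. By \eqref{coeff} and interior elliptic estimates, their $W^{1,2}$ norms over $|x|<b$ are $O((n+1)^2\|f\|_{L^2})$. In real dimension two, $W^{1,2}$ embeds compactly in $L^p$. The lemma now follows from \eqref{taylor}.
\end{proof}

We shall measure errors with the very weak norms
$$|f|_{-M}=\sup\big\{|\la f,\phi\ra|:\ \|\phi\|_{C^M(\overline\Omega)}\le1\big\},\qquad M=0,1,2,\dots$$

\begin{lem}\label{weak}
Let $b<b'<a$. For every $M$ and all sufficiently large $N$,
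$$\|h\|_{-N,p,b}+\|u\|_{-N,p,b}\lesssim S:=\|\Pi f\|_{-M,p,b'}+|f|_{-M}+|h|_{-M}.$$
\end{lem}

\begin{proof}
Testing $h$ against radial bump functions gives $|h|\lesssim\delta^{-M-4}|h|_{-M}$ over $|x|\le b'$. This bounds $h$. By \eqref{taylor}, it also gives $\|(\Pi f-h)_n\|_{L^p(|x|<b')}\lesssim(n+1)^LS$, where $L=M+5$.

For $\varphi(\zeta)\in C_c^\infty(|x|<b')$, use (F3) to solve $D\phi=\omega^n\varphi$ with $\phi$ fiberwise holomorphic and
$$\|\phi\|_{C^M(\overline\Omega)}\lesssim(n+1)^{M+3}\|\varphi\|_{C^{M+3}}\lesssim(n+1)^{M+3}\|\varphi\|_{W^{L,p'}} .$$
By \eqref{udef}, $\|u_n\|_{W^{-L,p}(|x|<b')}\lesssim(n+1)^LS$.

We now apply the interior $L^p$ estimate for $\p_\zeta$ to \eqref{coeff}, $L$ times, on shrinking intervals. Each step gains a derivative and loses a factor $n+1$. Thus $\|u_n\|_{L^p(|x|<b)}\lesssim(n+1)^{2L}S$, and by \eqref{taylor} any $N\geq2L+2$ will do.
\end{proof}

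We call $(s,p)\in\R\times(1,\infty)$ \emph{admissible} if $|s+1-2/p|<\nu$. Negative values of $s$ are allowed, and $(s,p)$ is admissible if and only if $(-s,p')$ is.

\begin{prop}\label{apriori}
Let $(s,p)$ be admissible and $\mu<b<b'<a$. The following hold for $f\in C^\infty(\overline\Omega)$.
\begin{itemize}
\item[(i)] There is $M$ such that $\|Pf\|_{s,p,b}\lesssim\|f\|_{C^M(\overline\Omega)}$.
\item[(ii)] If $p\ge2$, then $\|Pf\|_{s,p,b}\lesssim\|\Pi f\|_{s,p,b'}+|f|_{-M}+|Pf|_{-M}$ for every $M$.
\end{itemize}
\end{prop}

\begin{proof}
Choose $b<b_1<b_2<b'$ and $N\ge\max(4,-s)$. Let $s(x)$ be a smooth function with values in $[-N,s]$, equal to $s$ for $|x|\le b$ and to $-N$ for $|x|\geq b_1$. Let $\chi(x)\in C_c^\infty(-b_2,b_2)$ equal $1$ on $[-b_1,b_1]$.

We apply Proposition \ref{core} over $|x|\le b_2$, with $\sigma(x)=s(x)+1-2/p$ and with $k=m+1$ so large that also $m>s+1$. Then $\|F\|_*=\|\delta^{m-s(x)}F\|_{L^p(dV)}$. Put
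$$[F]^p=\int_{|x|<b_2}\|F(\cdot,\zeta)\|^p_{\cB_p^{s(x)}}\,dV(\zeta),\qquad \|F\|_-=\|F\|_{-N,p,b_2}.$$
By (F5), for every $t>0$,
\begin{equation}\label{lot}
[F]\approx\|\p^mF\|_*+\|F\|_-,\qquad \|\p^{m-1}F\|_*\le t[F]+C_t\|F\|_- .
\end{equation}
The second inequality follows by using the norm of order $m-1$ where $\delta$ is small, and Cauchy's estimates elsewhere. Note also that $[\chi'F]+[\chi''F]\lesssim\|F\|_-$.

Let $\eps>0$. The functions $\tilde h=\chi h_\eps$ and $\tilde u=\chi u_\eps$ belong to $\cO_{b_2}$, and \eqref{system} gives
$$D\tilde h=\chi'h_\eps,\qquad \tilde h+D^*\tilde u=\chi\Pi f-\chi'u_\eps .$$

Suppose that $p\ge2$. We apply Proposition \ref{core}(b) to $\p^m\tilde u$ and $\p^m\tilde h$. By \eqref{comm},
$$[\tilde u]+[\tilde h]\lesssim\|\Pi f\|_{s,p,b_2}+\|h_\eps\|_-+\|u_\eps\|_-+\|\p^{m-1}\tilde u\|_* .$$
The last term is absorbed by means of \eqref{lot}. Now let $\eps\to0$. We use Fatou's lemma on the left and Lemma \ref{limit} on the right. The term $\|\Pi f\|_{s,p,b_2}$ converges too, because $f$ is smooth and the coordinates depend smoothly on $\eps$. We obtain
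$$\|h\|_{s,p,b}\lesssim\|\Pi f\|_{s,p,b_2}+\|h\|_-+\|u\|_- .$$
To prove (ii) we may assume that $M\ge-s$, and it suffices to choose $N$ as in Lemma \ref{weak}. Statement (i) for $p\geq2$ follows from \eqref{Pi} and Lemma \ref{limit}.

Suppose that $p<2$. We have
$$DD^*\tilde u=D(\chi\Pi f)-\chi'h_\eps-\chi''u_\eps-\chi'Du_\eps .$$
By \eqref{Pi} and Lemma \ref{limit}, $[DD^*\tilde u]\lesssim\|f\|_{C^M}$ for suitable $M$. By \eqref{comm},
$$D_kD_k^*\p^m\tilde u=\p^mDD^*\tilde u+\frac{ikm}R\Big(\p^{m-1}D\tilde u+(V'-r)\p^{m-1}\tilde u\Big).$$
Proposition \ref{core}(a) and Lemma \ref{limit} now give
$$[\tilde u]+[D\tilde u]+\|\p^mD^*\tilde u\|_*\lesssim\|f\|_{C^M}+\|\p^{m-1}\tilde u\|_*+\|\p^{m-1}D\tilde u\|_* .$$
The last two terms are again absorbed by \eqref{lot}. Hence $[\tilde h]\lesssim\|f\|_{C^M}$, and (i) follows as $\eps\to0$.
\end{proof}

\section{Regularity on the whole worm}\label{back}

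It remains to treat the two ends $\Omega(b)=\Omega\cap\{|x|>b\}$, and to remove the weak norms.

Let $\mu<b<b'<a$. Add to $\eta$ a small multiple of a cutoff function that is supported in $(-b,b)$ and equals $1$ near $[-\mu,\mu]$. By Section \ref{basic}, this defines a strongly pseudoconvex domain $\Omega'\subset\Omega$ that agrees with $\Omega$ over $|x|\ge b$. Let $P'$ be its Bergman projection. Let $\chi(x)$ be smooth, equal to $0$ for $|x|\le b$ and to $1$ near $\{|x|\ge b'\}$.

\begin{lem}\label{ends}
For all $j$ and $M$, and all $f\in C^\infty(\overline\Omega)$,
$$\|Pf-P'(\chi f)\|_{C^j(\overline{\Omega(b')})}\lesssim|f|_{-M}+|Pf|_{-M}.$$
\end{lem}

\begin{proof}
Let $K'_\xi$ be the Bergman kernel of $\Omega'$ at $\xi\in\Omega(b')$. By (F2), both $(1-\chi)K'_\xi$ and $K'_\xi\,\dbar\chi$ are smooth up to the boundary, jointly with the parameter $\xi$. The second is a closed form on $\overline\Omega$.

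By (F3) we can solve $\dbar v_\xi=K'_\xi\,\dbar\chi$ on $\Omega$ so that every $\xi$-derivative of $v_\xi$ is bounded in $C^M(\overline\Omega)$. Let $\phi_\xi=\Phi\big((1-\chi)K'_\xi\big)$, with $\Phi$ given by (F4) on $\Omega'$ for the order $M+1$. Extended by zero, $\phi_\xi$ satisfies the same bounds.

With $h=Pf$, we have $\la h-f,\chi K'_\xi-v_\xi\ra=0$, because $\chi K'_\xi-v_\xi\in A^2(\Omega)$. Therefore
$$h(\xi)=\la h,\chi K'_\xi\ra+\la h,\phi_\xi\ra=P'(\chi f)(\xi)+\la h-f,v_\xi\ra+\la h,\phi_\xi\ra .$$
Differentiation in $\xi$ completes the proof.
\end{proof}

\begin{thm}\label{suff}
If $(s,p)$ is admissible and $s\ge0$, then $P$ is bounded on $W^{s,p}(\Omega)$.
\end{thm}

\begin{proof}
\emph{Step 1: the weak norm.} Let $(s,p)$ be any admissible pair, with $s\in\R$, and let $\mu<b<a$. By Proposition \ref{apriori}(i), Lemma \ref{ends} and (F2), for large $M$ we have
$$\|P\phi\|_{-s,p',b}+\|P\phi\|_{L^\infty(\Omega(b))}\lesssim\|\phi\|_{C^M},\qquad\phi\in C^\infty(\overline\Omega).$$
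Since $\la Pf,\phi\ra=\la f,P\phi\ra$, the duality in (F5) gives
\begin{equation}\label{weakP}
|Pf|_{-M}\lesssim\|\Pi f\|_{s,p,b}+\|f\|_{L^1(\Omega(b))}.
\end{equation}
In particular, when $s\ge0$, \eqref{Pi} gives
\begin{equation}\label{weakW}
|f|_{-M}+|Pf|_{-M}\lesssim\|f\|_{W^{s,p}} .
\end{equation}

\emph{Step 2: the middle part.} We claim that, for $s\geq0$ and every $b\in(\mu,a)$,
\begin{equation}\label{mid}
\|Pf\|_{s,p,b}\lesssim\|f\|_{W^{s,p}} .
\end{equation}
For $p\ge2$, this follows from Proposition \ref{apriori}(ii), \eqref{Pi} and \eqref{weakW}.

Let $p<2$, $b<b'<a$ and $g\in\cO_b$. By \eqref{Pi} and duality, and by \eqref{weakP} for the pair $(-s,p')$, we have $|g|_{-M}+|Pg|_{-M}\lesssim\|g\|_{-s,p',b}$ for large $M$. We apply Proposition \ref{apriori}(ii) to the pair $(-s,p')$. We also apply Lemma \ref{ends}, in which $\chi g=0$. This gives
$$\|Pg\|_{-s,p',b'}+\|Pg\|_{L^\infty(\Omega(b'))}\lesssim\|g\|_{-s,p',b}.$$
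Hence $|\la Pf,g\ra|=|\la f,Pg\ra|\lesssim\|f\|_{W^{s,p}}\|g\|_{-s,p',b}$. Taking the supremum over $g$ proves \eqref{mid}.

\emph{Step 3: conclusion.} Let $h=Pf$, $m=\lfloor s\rfloor+1$ and $|\alpha|\le m$, where $\p^\alpha$ is a derivative in $(z,\zeta)$. Fix $\mu<b<b'<b''<a$.

On $\Omega(b')$ the distances to $\p\Omega$ and to $\p\Omega'$ are comparable. By Lemma \ref{ends}, \eqref{weakW}, (F1) and (F2),
$$\|d^{m-s}\p^\alpha h\|_{L^p(\Omega(b'))}\lesssim\|P'(\chi f)\|_{W^{s,p}(\Omega')}+\|f\|_{W^{s,p}}\lesssim\|f\|_{W^{s,p}} .$$
Over $|x|\le b''$ we have $d\approx\delta$. We compare the norms of orders $0$ and $m$ on $\cB_p^{s-m}$ in each fiber, and then use Cauchy's estimates on balls of radius comparable to $\delta$. For a suitable compact set $K\subset\Omega\cap\{|x|<b''\}$, this gives
\begin{align*}
\|\delta^{m-s}\p^\alpha h\|_{L^p(|x|<b')}&\lesssim\|\delta^{2m-s}\p^\alpha\p_z^mh\|_{L^p(|x|<b')}+\|h\|_{L^p(K)}\\
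&\lesssim\|\delta^{m-s}\p_z^mh\|_{L^p(|x|<b'')}+\|h\|_{L^p(K)}\lesssim\|h\|_{s,p,b''}.
\end{align*}
The theorem follows from \eqref{mid} and (F1).
\end{proof}

\section{Irregularity}\label{irr}

\begin{prop}\label{nec}
Let $\mu<\infty$ and $s\geq0$. If $\|Pf\|_{W^{s,p}}\lesssim\|f\|_{W^{s,p}}$ for all $f\in C_c^\infty(\Omega)$, then $(s,p)$ is admissible.
\end{prop}

\begin{proof}
Let $\sigma=s+1-2/p$ and $m=\lfloor s\rfloor+1$. For $c>0$ let $\cD_c=\{\Re(ze^{-ix})>0,\ |x|<c\}$. On $\cD_c$ we write $\log z=v+i\theta$, with $|\theta-x|<\pi/2$. The dilated domains
$$\Omega^t=\{(tz,\zeta):(z,\zeta)\in\Omega\}=\{|z|^2/t+t\eta(x)<2\Re(ze^{-ix})\}$$
are contained in $\cD_a$. As $t\to\infty$, they eventually contain any compact subset of $\cD_\mu$, and their characteristic functions tend almost everywhere to that of $\cD_\mu$.

Take a smooth $\varphi\ge0$, $\varphi\not\equiv0$, supported in $|x|<\frac12\min(\mu,1)$. Set
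$$f=z^{-1}\varphi(v)\varphi(\theta)\varphi(x)\in C_c^\infty(\cD_\mu).$$
Let $h^t$ be the Bergman projection of $f$ on $\Omega^t$, extended by zero. Along a sequence $t\to\infty$, it converges weakly in $L^2$ to some $h\in A^2(\cD_\mu)$. The limit is independent of $y$, and $\la h-f,\phi\ra_{\cD_\mu}=0$ for all $\phi\in A^2(\cD_a)$.

The function $f_t=f(tz,\zeta)$ satisfies $Pf_t=h^t(tz,\zeta)$. Also $\|f_t\|_{W^{s,p}(\Omega)}\lesssim t^{s-2/p}$, first for integer $s$ and then by interpolation. The hypothesis, (F1) and a change of variables show that
$$\big(2\Re(ze^{-ix})-|z|^2/t\big)^{m-s}\,\p_z^mh^t$$
is bounded in $L^p(\Omega^t\cap\cD_\mu)$. By Fatou's lemma,
\begin{equation}\label{fatou}
\big(\Re(ze^{-ix})\big)^{m-s}\,\p_z^mh\in L^p(\cD_\mu).
\end{equation}

We now compute $h$. Since it is holomorphic and independent of $y$, we have $zh=g(v+i\theta)$ with $g$ holomorphic on $|\theta|<\mu+\pi/2$. The function $g$ is square integrable on every smaller strip, so the Fourier transform of $g(\cdot+i\theta)$ is $e^{-\xi\theta}\hat g(\xi)$. We test $h-f$ against the functions $z^{-1}\int\chi(\xi)z^{i\xi}d\xi\in A^2(\cD_a)$, with $\chi\in C_c^\infty(\R)$. By Plancherel's theorem $\hat g=E/I$, where
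\begin{align*}
I(\xi)&=\int_{-\mu}^\mu\int_{x-\pi/2}^{x+\pi/2}e^{-2\xi\theta}\,d\theta\,dx=\frac{\sinh(2\mu\xi)\sinh(\pi\xi)}{\xi^2},\\
E(\xi)&=\hat\varphi(\xi)\int\varphi(\theta)e^{-\xi\theta}\,d\theta\int\varphi(x)\,dx .
\end{align*}
The function $E$ is entire, and $E(\pm i\nu)\ne0$ by the choice of $\varphi$. Thus $z^{m+1}\p_z^mh=g_m(v+i\theta)$, where
$$\hat g_m(\xi)=(i\xi-1)\cdots(i\xi-m)\,E(\xi)/I(\xi).$$
This is a Schwartz function on $\R$, and it is meromorphic on $\C$. It has poles at both $i\nu$ and $-i\nu$. Indeed, the polynomial factor vanishes at one of these points only if $\nu$ is an integer. In that case its zero is simple, while that of $I$ is double.

We restrict \eqref{fatou} to small $|x|$ and $|\theta|$ and use the mean value inequality. This gives $e^{-\sigma v}g_m(v)\in L^p(\R)$. If $\sigma\neq0$, the Fourier integral of $g_m$ therefore converges, and is holomorphic, between the lines $\R$ and $\R-i\sigma$. By H\"older's inequality,
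$$|\hat g_m(-it)|\lesssim1+|\sigma-t|^{-1/p'}\qquad\text{for $t$ between $0$ and $\sigma$}.$$
As $1/p'<1$, there is no pole on the closed segment from $0$ to $-i\sigma$. Hence $|\sigma|<\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Theorem \ref{suff} and Proposition \ref{nec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
We use two facts from \cite{KPS}. First, the substitution $z_1=2e^{iw}$ identifies $\cW_\infty$ biholomorphically with
$$\big\{(w,z_2):\ \Im w>0,\ |\Re w-\log|z_2|^2|<\arccos e^{-\Im w}\big\}.$$
Second, let $h_j$ denote the $j$-th Fourier component of a function $h$ under rotations of $z_2$. Then for every $j\in\mathbb Z$ there is $h\in A^2(\cW_\infty)$ with $h_j\neq0$.

Let $h\in A^2(\cW_\infty)$. The fibers over $w$ are annuli, so
$$z_1z_2h_j=g_j(w)\,(z_2e^{-w/2})^{j+1}$$
with $g_j$ holomorphic on the upper half-plane. Here $|z_2|\approx e^{\Re w/2}$. From $h_j\in L^2$ we get $g_j\in L^2(\{\Im w>1\})$, so $g_j$ is bounded on $\Im w\ge2$. Unless $g_j=0$, this forces
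\begin{equation}\label{logint}
\int_\R\frac{\log|g_j(t+2i)|}{1+t^2}\,dt>-\infty .
\end{equation}

If $h\in L^p$, then $h_j\in L^p$, and so $g_j\,e^{(1/p-1/2)\Re w}\in L^p(\{1<\Im w<3\})$. By the mean value inequality, $|g_j(t+2i)|\lesssim e^{(1/2-1/p)t}$. For $p\ne2$ this is incompatible with \eqref{logint}. Hence every $h_j$ vanishes.

Now let $h\in W^{s,2}$, where we may assume $0<s<1$, and let $j\ne0$. For any $F$ we have $\|F_j\|_{L^2}\le\|F\|_{L^2}$. Differentiating in $\arg z_2$ gives $\|F_j/z_2\|_{L^2}\lesssim\|F\|_{W^{1,2}}$. By interpolation, $|z_2|^{-s}h_j\in L^2$. Thus $|g_j(t+2i)|\lesssim e^{st/2}$, and \eqref{logint} fails again. Hence $h=h_0$.

Finally, $P_\infty(C_c^\infty)$ is dense in $A^2(\cW_\infty)$. So there is $f\in C_c^\infty$ with $(P_\infty f)_1\neq0$, and this $f$ has the stated property.
\end{proof}

\section{Concluding Remarks}

The range in Theorem \ref{main} depends on the winding alone, and not on the function $\eta$. When $\mu\le\pi/2$, the projection is bounded on $L^p$ for every $1<p<\infty$, although it does not preserve smoothness up to the boundary \cite{Ch96}. When $\mu>\pi/2$ and $p\le2/(1+\nu)$, it is unbounded on $L^p$ and yet bounded on $W^{s,p}$ for $s$ near $2/p-1$. Thus, for fixed $p$, the set of good exponents $s$ need not contain $0$.

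Theorem \ref{infinite} comes from the behavior of holomorphic functions as $z_2\to0$ or $z_2\to\infty$. It complements the kernel asymptotics of \cite{KPS}, which locate a singularity at the annulus.

We have not considered weak-type estimates on the lines $|s+1-2/p|=\nu$, nor the higher-dimensional worms of \cite{BS}. The latter are fibered by balls, so the method of Sections \ref{bundle} and \ref{weighted} may be of use there.

\end{document}
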